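# The Potts model on planar maps with even degrees: universality of the critical exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the ferromagnetic $q$-state Potts model, $0<q<4$, on planar maps whose vertices have even, bounded degrees, with an arbitrary weight for each degree. At every temperature, the partition function in size $n$ is asymptotic to $C\mu^n n^{-\alpha}$. The exponent $\alpha$ is either $5/2$ or one of the two values predicted by Knizhnik, Polyakov and Zamolodchikov for the critical and tricritical Potts models.

For $q\le2$, the critical exponent occurs for every choice of weights, and the tricritical one never does. On tetravalent maps this holds for all $q<4$, and we find the critical temperature in closed form. The proofs combine a system of tree equations with an energy inequality, which replaces the exact solution of the model.

## 1. Introduction

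In most families of rooted planar maps, the number of objects of size $n$ grows like $\mu^n n^{-5/2}$. The constant $\mu$ depends on the family, but the exponent does not. Two-dimensional quantum gravity predicts a similar rigidity for maps that carry spins. Consider the Potts model with

$$q=4\cos^2(\pi\theta),\qquad 0<\theta<1/2 .$$

According to Knizhnik, Polyakov and Zamolodchikov [21], the exponent $5/2$ should become $2+\theta/(1-\theta)$ at a critical point and $2+\theta$ at a tricritical point, whatever the family of maps.

This prediction has been tested on lattices where the model can be solved.

- **The Ising model ($q=2$).** Boulatov and Kazakov [8] treated cubic and tetravalent maps. Bousquet-Mélou and Schaeffer [10] proved with trees that the generating function is algebraic for all bounded degrees, but did not study its singularities. Rigorous asymptotic results for triangulations and for tetravalent maps are in [1, 25].
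- **Other values of $q$.** Physicists have computed exponents from matrix integrals [3, 15, 20, 26] and from loop models [7]. Bernardi and Bousquet-Mélou [4, 5] solved the model on triangulations and on general maps. Bousquet-Mélou and Notarantonio [9] recently established the exponent $11/5$ for three states on triangulations.
- **The self-dual model on general maps.** Here Sheffield's bijection [24] applies. It gives the critical exponent up to a factor $n^{o(1)}$ [19], and convergence of these maps to Liouville quantum gravity has been announced [23].

All these arguments depend on an explicit solution or on a special encoding. We prove the prediction for all $q\in(0,4)$ and all finite families of even degree weights, where neither is available in general. To our knowledge, the result is new even for three states on tetravalent maps.

The degree weights enter the problem through one polynomial $Q$, defined by tree equations similar to those of [10]. Given $Q$, the generating function solves a linear integral equation. Since trees have nonnegative weights, $Q'$ is concave, and this makes the integral equation coercive for every $q<4$. Only a few degenerations then remain possible, and their local form does not depend on $Q$.

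Several of our tools are borrowed. The reduction of Section 3.2 is a combinatorial form of Kazakov's use of an external field [20], and of the rational parametrization of that model (see [17]). The gasket decomposition comes from [6, 22]. Its use to locate the phases of a loop model follows [6, 7] and the work of Budd and Chen [12]. The local solutions of Section 4.3 are classical in the $O(n)$ model [16].

## 2. An overview of the results

Fix an even integer $d\ge4$ and weights $g_4,g_6,\dots,g_d\ge0$, with $g_d>0$. All other $g_k$ are zero. Maps are planar and rooted. The Potts partition function of a graph $M$ is

$$\mathcal P_M(q,\nu)=\sum_{\mathcal S\subseteq E(M)}(\nu-1)^{|\mathcal S|}q^{k(\mathcal S)},$$

where $k(\mathcal S)$ is the number of components of the spanning subgraph $\mathcal S$. For integer $q$, it counts $q$-colourings with a weight $\nu$ per monochromatic edge. Throughout, $0<q<4$ and $\nu>1$. Define

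$$Z(t)=\sum_n Z_nt^n=\sum_M t^{\#\text{faces}}\ \mathcal P_M(q,\nu)\prod_v g_{\deg v}.$$

By Euler's relation, $Z_n=0$ unless $n-2$ is a multiple of $p=\gcd\{k/2-1:g_k>0\}$. Asymptotic statements are restricted to such $n$.

We also use the series $F_\ell(t)$ of maps with a *free boundary* of length $2\ell$. The root vertex of such a map has degree $2\ell$ and carries neither a spin nor a weight. The Potts partition function is computed after deleting this vertex, and the power of $t$ is $\#\text{faces}-1$.

### 2.1. Tetravalent maps

We begin with the most explicit case. Let $\Lambda(a)=\Gamma(a-\theta)\Gamma(a)\Gamma(a+\theta)$.

**Theorem 2.1 (Potts on tetravalent maps).** *Let $d=4$, and put*

$$\nu_c=1-q+2\pi^{3/2}\sqrt q\ \frac{\Lambda(7/6)}{\Lambda(5/6)^2}.$$

*For each $\nu>1$ there are constants $C,t_c>0$ such that*

$$Z_n\sim C\,t_c^{-n}\,n^{-5/2}\quad\text{if }\nu\ne\nu_c,\qquad Z_n\sim C\,t_c^{-n}\,n^{-2-\theta/(1-\theta)}\quad\text{if }\nu=\nu_c .$$

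**Remarks**

**1.** For $q=2$, the duplication formula gives $\nu_c=4$, as in [8, 25]. For $q=1$, the triplication formula gives $\nu_c=3$. This matches the threshold $1/3$ of bond percolation on quadrangulations [2].

**2.** For $q=3$ we obtain $\nu_c\approx4.840$ and the exponent $11/5$.

**3.** By duality, the same exponents hold on quadrangulations, with critical point $1+q/(\nu_c-1)$.

### 2.2. General degree weights

Our central result lists all possible behaviours.

**Theorem 2.2 (Universality).** *Take any $q\in(0,4)$, any $\nu>1$ and any weights as above. Let $t_c$ be the radius of convergence of $Z$. There are constants $C,C',u>0$ such that*

$$Z_n\sim C\,t_c^{-n}\,n^{-\alpha},\qquad F_\ell(t_c)\sim C'\,u^{2\ell}\,\ell^{-\beta},$$

*where $(\alpha,\beta)$ is given by one line of the following table.*

| type of $\nu$ | $\alpha$ | $\beta$ |
|---|---|---|
| generic | $5/2$ | $3/2$ or $5/2$ |
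| critical | $2+\theta/(1-\theta)$ | $2-\theta$ |
| tricritical | $2+\theta$ | $2+\theta$ |

**Theorem 2.3 (Existence of a critical point).** *Assume that $q\le2$, with arbitrary weights, or that $d=4$. Then no $\nu$ is tricritical, and the critical values of $\nu$ form a non-empty compact subset of $(1,\infty)$.*

**Remarks**

**1.** The clusters of the dual random-cluster model are bipartite Boltzmann maps (Section 3.3), and $\beta$ is their type in the sense of [13]. At a critical point they therefore belong to the class treated in [14], whose scaling limit is the stable gasket of index $3/2-\theta$.

**2.** For $d>4$, we do not prove that the critical value is unique. For $d>4$ and $q>2$, we do not determine which weights give which lines of the table. Odd degrees and $q=4$ are not covered.

**Outline of the paper.** Section 3 establishes the combinatorial equations. Section 4 studies the linear problem to which they lead. Theorem 2.2 is proved in Section 5. Sections 6 and 7 apply this analysis to prove Theorems 2.3 and 2.1.

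## 3. Maps, trees and gaskets

We write

$$b=\nu-1,\qquad c=q+b,\qquad U(y)=\sum_kg_ky^{k-1},\qquad K(y)=y-bU(y).$$

A dot denotes a derivative in $t$. The symbols $[z^{\ge0}]$ and $[z^{<0}]$ select the nonnegative and negative powers in a Laurent series.

### 3.1. Contracting the root edge

Call the edges of $\mathcal S$ *open* and the others *closed*. Consider pairs $(M,\mathcal S)$ in which the root vertex has any degree. Give such a pair the weight

$$t^{\#\text{faces}-1}\,b^{|\mathcal S|}\,q^{k(\mathcal S)-1}\prod_{v\ne\text{root}}g_{\deg v}.$$

The half-edges around the root vertex spell a word in the letters $X$ (closed) and $O$ (open). Let $\tau(H)$ be the total weight of the pairs that spell the word $H$, with $\tau(1)=1$. Extend $\tau$ linearly. It is invariant under cyclic rotation of words. With $Y=X+O$,

$$F_\ell=\tau(X^{2\ell}),\qquad Z(t)=qt\sum_kg_k\,\tau(Y^k).\tag{3.1}$$

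By Euler's relation, a map counted by $t^j$ has root degree at most $2j$ and at most $2j$ edges. Hence $|\tau(H)|\le(C|t|)^{|H|/2}$ for small $t$. The series

$$w(x)=bt\,\tau\Big(\frac1{x-X}\Big),\qquad G(y)=bt\,\tau\Big(\frac1{y-Y}\Big)$$

thus converge outside a disc of radius $O(\sqrt{|t|})$. Both are odd.

For a letter $L$, let $\partial_LH$ be the sum of $H_1\otimes H_2$ over all factorizations $H=H_1LH_2$. Contract the root edge if it is not a loop. If it is a loop, split the map along it. For any word $H$ and any polynomial $h$, this gives

$$\tau(OH)=b\,\tau(U(Y)H)+bt\,(\tau\otimes\tau)(\partial_OH),\tag{3.2}$$

$$\tau(Xh(X))=q\,\tau(U(Y)h(X))+t\,(\tau\otimes\tau)(\partial_Xh(X)).\tag{3.3}$$

The factor $q$ appears in (3.3) because all edges at the root vertex are closed, so that the contraction merges two distinct components.

### 3.2. The tree equations

**Proposition 3.1.** *Define $y(z)=z+\sum_{j\ge0}a_jz^{-2j-1}$, an odd polynomial $P$ and a series $\zeta(x)$ by*

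$$P(z)=[z^{\ge0}]\,bU(y(z)),\qquad \zeta=x+P(\zeta),\qquad a_j=bt\,\tau\big(\zeta(X)^{2j}\zeta'(X)\big).\tag{3.4}$$

*Put $Q(z)=z-P(z)$ and*

$$f(x)=\zeta(x)+bt\,\tau\Big(\frac{\zeta'(X)}{\zeta(x)-\zeta(X)}-\frac1{x-X}\Big).\tag{3.5}$$

*Then, for every polynomial $h$,*

$$Q(z)=K(y(z))-G(y(z)),\qquad \tau(Yh(X))=\tau(f(X)h(X)).\tag{3.6}$$

The system (3.4) determines its unknowns order by order in $t$. All their coefficients are nonnegative, and the leading term of $P$ is $bg_dz^{d-1}$.

*Proof.* Fix a small $r>0$, then take $t$ small. We construct $y$ from the first equation of (3.6), and then check (3.4).

The map $y\mapsto z+[z^{<0}]\big(bU(y)+G(y)\big)$ is a contraction near $y=z$, for the norm $\sum|c_k|r^k$ on Laurent series $\sum c_kz^k$. Its fixed point is odd and holomorphic for $|z|>r$. It satisfies $K(y)-G(y)=Q$, with $P$ given by the first equation of (3.4).

Apply (3.2) to $H=(x-X)^{-1}(y-Y)^{-1}$. Since $O-bU(Y)=K(Y)-X$ and $\partial_OH=H\otimes(y-Y)^{-1}$, we obtain

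$$\big(K(y)-G(y)-x\big)\big(1-bt\,\tau(H)\big)=K(y)-x-bt\,\tau\Big(\frac{K(y)-K(Y)}{y-Y}\,\frac1{x-X}\Big).$$

The right-hand side is a polynomial in $y$. After division by its leading coefficient, it begins

$$y^{d-1}-w(x)\,y^{d-2}+\big(\text{const}-\tilde w(x)\big)\,y^{d-3},\qquad \tilde w(x)=bt\,\tau\Big(\frac Y{x-X}\Big).$$

Let $\zeta_1(x),\dots,\zeta_{d-1}(x)$ be the roots of $Q(z)=x$. For large $x$, the values $y_i=y(\zeta_i(x))$ are distinct and cancel the left-hand side. They are therefore the roots of this polynomial. By analytic continuation, for $|x|\ge2r$,

$$\sum_iy_i=w,\qquad\sum_{i<j}y_iy_j=\text{const}-\tilde w.$$

In the disc $|x|\le4r$, one root $\zeta_1=\zeta$ is small and the others stay away from $0$. The symmetric functions of $y_2,\dots,y_{d-1}$ are thus holomorphic in this disc. Put $f=-\sum_{i\ge2}y_i$.

The first identity reads $y(\zeta(x))=w(x)+f(x)$. Integrating it against $\zeta^{2j}\zeta'\,dx$ on the circle $|x|=3r$ gives the formula for $a_j$, and (3.5) follows. The second identity shows that $\tilde w-fw$ is holomorphic in the disc. Integrating it against $h\,dx$ gives the second equation of (3.6). ∎

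By (3.2), $b\,\tau(U(Y)h(X))=\tau((Y-X)h(X))$. Equation (3.3) therefore becomes

$$\tau(Xh(X))=\frac qb\,\tau\big((f(X)-X)h(X)\big)+t\,(\tau\otimes\tau)(\partial_Xh(X)).\tag{3.7}$$

### 3.3. The gasket

Take a pair $(M,\mathcal S)$ counted by $F_\ell$, and keep in the dual map the edges dual to closed edges. The component that contains the boundary is the *gasket*. It is an arbitrary bipartite map with a boundary of length $2\ell$.

Each open component lies within one face of the gasket, so the weight of the pair factorizes over these faces. Hence $tF_\ell$ counts bipartite maps with weight $t$ per vertex and some weight $h_k(t)$ per inner face of degree $2k$. The series $h_k$ has nonnegative coefficients, and $h_k(0)\ge qg_{2k}$.

The root-edge equation for these maps is (3.7), with $\sum h_kx^{2k-1}$ in place of $\frac qb(f-x)$. It follows that

$$\sum_{k\ge1}h_kx^{2k-1}=\frac qb\,(f(x)-x).\tag{3.8}$$

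Indeed, the difference $D$ of the two sides satisfies $\tau(D(X)h(X))=0$ for all $h$. Give $x$ degree $1$ and $t$ degree $2$. If $D\neq0$, take for $h$ its homogeneous part $D_0$ of lowest degree. To leading order, $\tau$ is the semicircle law of variance $t$. The integral of $D_0^2$ for this law would vanish, which is impossible.

Define

$$\Phi(r)=\sum_{k\ge1}\binom{2k-1}kh_kr^k,\qquad R=t+\Phi(R).$$

Bipartite maps with boundary length $2\ell$ and a marked vertex, which receives no weight, are counted by $\binom{2\ell}\ell R^\ell$; see [11, 6]. This series dominates $F_\ell$ coefficientwise. Integrating it in the vertex weight, with the $h_k$ frozen, gives

$$tF_\ell=\binom{2\ell}\ell\int_0^Rr^\ell\,(1-\Phi'(r))\,dr.\tag{3.9}$$

### 3.4. Positive values of $t$

Let $P$ be any odd polynomial with nonnegative coefficients, leading term $bg_dz^{d-1}$ and $P'(0)<1$. Then $Q'=1-P'$ is even and concave, with a unique positive zero $z_*$. Put $u_*=Q(z_*)$. The tree series $\zeta$ has radius of convergence $u_*$, and it inverts $Q:[-z_*,z_*]\to[-u_*,u_*]$. We call a pair $(R,P)$ *admissible* if

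$$0<u:=2\sqrt R<u_*.$$

Let $t_c$ be the supremum of the $t>0$ at which the series $R$ and $P$ converge and form an admissible pair. Section 5 will show that it is the radius of convergence of $Z$.

As $t$ grows, $u$ increases and $u_*$ decreases. The inequalities $t\le R$ and $P'(u)<1$ show that $t_c<\infty$, and that $R$ and $P$ converge at $t_c$. At that point $u\le u_*$.

Let $0<t<t_c$. Since $F_\ell\le u^{2\ell}$, equations (3.4) and (3.5) show that $y$ converges for $|z|>\zeta(u)$ and that $f$ converges for $|x|<u_*$. Differentiating the definition of $R$ gives

$$\Delta_1\dot R=1+\dot\Phi(R),\qquad\text{where }\Delta_1:=1-\Phi'(R).\tag{3.10}$$

Thus $\Delta_1>0$. By (3.9),

$$w(x)=\int_{-u}^u\frac{\rho(x')\,dx'}{x-x'},\qquad\rho(x)=\frac b\pi\int_{x^2/4}^R\frac{1-\Phi'(r)}{\sqrt{4r-x^2}}\,dr>0.\tag{3.11}$$

Equation (3.7) says that $w^2-(cx-qf)w$ is holomorphic for $|x|<u_*$. Hence $2w-cx+qf$ is the product of $\sqrt{x^2-u^2}$ and a holomorphic function. By (3.11), the value of this function at $u$ is $-b\Delta_1$.

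By (3.4), $y(z)=z+\int\rho\,\zeta'\,dx/(z-\zeta(x))$. This function is holomorphic outside $J=\zeta([-u,u])$. We still have $y(\zeta(x))=w+f$ and, by partial fractions, $\sum_iy(\zeta_i(x))=w$. Consequently

$$y(\zeta(x)+i0)+y(\zeta(x)-i0)+(2-q)\sum_{i\ge2}y(\zeta_i(x))=cx\qquad(|x|<u).\tag{3.12}$$

## 4. A linear problem

### 4.1. The energy inequality

Given an admissible pair and constants $S,m,\lambda$, we look for a function $\omega(z)$ with the following properties, where $V=\omega/Q'$.

- **(a)** $\omega$ is holomorphic outside $J$, and continues analytically across the interior of $J$ from either side. It is $O(|z\mp\zeta(u)|^{-1/2})$ at the endpoints, and $\omega=\lambda+m/z+O(z^{-2})$ at infinity.
- **(b)** For $|x|<u$,
$$V(\zeta(x)+i0)+V(\zeta(x)-i0)+(2-q)\sum_{i\ge2}V(\zeta_i(x))=S.$$

The sum remains holomorphic when some of the roots $\zeta_2,\dots,\zeta_{d-1}$ collide, since it is a sum of residues of $\omega\,dz/(Q-x)$.

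Differentiating (3.12) in $x$, and then in $t$ at fixed $x$, gives two solutions:

$$\omega^\circ=y'\ \text{ for }(S,m,\lambda)=(c,0,1),\qquad\omega^\bullet=y'\dot P+Q'\dot y\ \text{ for }(S,m,\lambda)=(0,b,0).\tag{4.1}$$

The behaviour of $\omega^\bullet$ at infinity follows from (3.6), which gives $\omega^\bullet=y'\,\dot G(y)$.

Any solution can be written as $\omega(z)=\lambda+\int\sigma(x)\,dx/(z-\zeta(x))$. By partial fractions,

$$W(x):=\sum_iV(\zeta_i(x))=\int\frac{\sigma(x')\,dx'}{x-x'}.$$

Moreover $V(\zeta(x))=W(x)+\varphi(x)$, where

$$\varphi(x)=\lambda\zeta'(x)+\int\sigma(x')\,\partial_x\log\frac{\zeta(x)-\zeta(x')}{x-x'}\,dx'\tag{4.2}$$

is holomorphic for $|x|<u_*$. For the solutions (4.1), the pair $(W,\varphi)$ equals $(w',f')$ and $(\dot w,\dot f)$ respectively.

**Lemma 4.1.** *If $S=m=\lambda=0$, then $\omega=0$. This also holds for $u=u_*$, with the endpoint condition replaced by $\omega=O(|z\mp z_*|^{\gamma-1})$ for some $\gamma>0$.*

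*Proof.* Consider a solution with $m=0$ and real $S,\lambda$. We may assume that $\sigma$ is real. Let $\varrho$ be its primitive vanishing at $\pm u$, and let $\tilde\varrho=\varrho\circ Q$ on $J$. Extend both by zero. Their derivatives lie in $L^r$ for some $r>1$. Condition (b) reads

$$(2-q)\ \mathrm{p.v.}\!\int\frac{\varrho'(x')\,dx'}{x-x'}+q\,\zeta'(x)\ \mathrm{p.v.}\!\int\frac{\tilde\varrho'(z)\,dz}{\zeta(x)-z}=S-q\lambda\zeta'(x).$$

Multiply by $\varrho$ and integrate. This gives

$$(2-q)\|\varrho\|^2+q\|\tilde\varrho\|^2=\int\varrho\,(S-q\lambda\zeta')\,dx,\qquad\|\varrho\|^2:=\frac12\iint_{\mathbb R^2}\frac{(\varrho(x)-\varrho(x'))^2}{(x-x')^2}.\tag{4.3}$$

We claim that $\|\varrho\|^2\le2\|\tilde\varrho\|^2$. With $I=[-u_*,u_*]$,

$$\|\varrho\|^2=\frac12\iint_{I^2}\frac{(\varrho(x)-\varrho(x'))^2}{(x-x')^2}+\int_I\varrho(x)^2\Big(\frac1{u_*-x}+\frac1{u_*+x}\Big)dx,$$

and the same formula holds for $\tilde\varrho$ on $[-z_*,z_*]$. Since $Q'$ is concave,

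$$\frac{Q(z)-Q(z')}{z-z'}\ge\frac{Q'(z)+Q'(z')}2.$$

For $z,z'\in(-z_*,z_*)$, it follows that

$$\frac{Q'(z)Q'(z')}{(Q(z)-Q(z'))^2}\le\frac1{(z-z')^2},\qquad\frac{Q'(z)}{u_*\mp Q(z)}\le\frac2{z_*\mp z}.$$

The substitution $x=Q(z)$ proves the claim. The left-hand side of (4.3) is therefore at least $\min(q,4-q)\,\|\tilde\varrho\|^2$, and the lemma follows. ∎

Apply (4.3) to $\omega^\circ$, for which $\varrho=\rho>0$. Since $\zeta'\ge1/Q'(0)$, we obtain an inequality needed in Section 6:

$$c\,Q'(0)\ge q\qquad(0<t\le t_c).\tag{4.4}$$

### 4.2. Existence and positivity

We use standard facts on holomorphic families of vector bundles over the Riemann sphere [18, Ch. 10]. The number $\dim H^0-\dim H^1$ is locally constant. If $H^0=H^1=0$ for one member, the same holds for nearby members. In that case, a $1$-cocycle that depends holomorphically on the parameters is the coboundary of a unique $0$-cochain, which also depends holomorphically on them.

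**Proposition 4.2.** *For every admissible pair, the problem (a)–(b) has a unique solution. If $-S,m,\lambda\ge0$, the moments of $\sigma$ are power series with nonnegative coefficients in $R$ and the coefficients of $P$. These series converge at every admissible pair.*

*Proof.* For an open set $\Omega$ of the $x$-sphere, consider the solutions on $Q^{-1}(\Omega)$ of the homogeneous problem. They form a sheaf of modules over the holomorphic functions of $x$. This sheaf is locally free of rank $d-1$:

- Away from $[-u,u]$, it is the direct image under $Q$ of the holomorphic differentials $\omega\,dz$.
- On $(-u,u)$, it is isomorphic to the same direct image, since (b) determines the lower boundary value from the upper one.
- Near $\pm u$, condition (b) says that $2V(\zeta(x))+(2-q)\sum_{i\ge2}V(\zeta_i(x))$ is $(x\mp u)^{-1/2}$ times a holomorphic function.

We thus have a vector bundle, which depends holomorphically on $(q,u,P)$.

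For $q=2$, the conditions say that $\omega\sqrt{z^2-\zeta(u)^2}$ is holomorphic and vanishes at infinity. The bundle is then the direct image of $\mathcal O(-1)$, which has no cohomology. Hence $\dim H^0=\dim H^1$ for all $q$, and both vanish for $0<q<4$ by Lemma 4.1.

The inhomogeneous problem has local solutions. Take $\omega=\lambda+m/z$ near infinity, $V=S/2$ near $J$, and $0$ elsewhere. Their differences form a cocycle. There is therefore a unique global solution, analytic in $(u,P)$.

Condition (b) can be written $W(x+i0)+W(x-i0)=S-q\varphi(x)$. Equivalently,

$$W=\frac1{\sqrt{x^2-4R}}\Big(m+\frac12[x^{<0}]\,(q\varphi-S)\big(x-\sqrt{x^2-4R}\big)\Big).\tag{4.5}$$

The logarithm in (4.2) equals

$$-\log\Big(1-\frac{P(\zeta(x))-P(\zeta(x'))}{\zeta(x)-\zeta(x')}\Big),$$

so it has nonnegative coefficients. For small $R$, the system (4.2), (4.5) is a contraction on Laurent series on the circle $|x|=u_*/2$. Iterating it gives series with nonnegative coefficients. For fixed $P$, their sums are analytic along $0\le R<u_*^2/4$. By Pringsheim's theorem they converge on this whole interval. ∎

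By linearity, $\omega^\circ,\omega^\bullet,\varphi^\circ,\varphi^\bullet$ are holomorphic in $(R,P)$ near any complex pair dominated, coefficient by coefficient, by an admissible pair. The domains in $z$ and $x$ are $|z|>\zeta(u)$ and $|x|<u_*$, computed for the admissible pair. We also record from (4.5) that

$$W^\bullet(x)\ge b/\sqrt{x^2-u^2}\qquad(x>u).\tag{4.6}$$

### 4.3. When the cut reaches the branch point

Fix a polynomial $P_0$ as in Section 3.4, let $u_0=u_*(P_0)$, and let $\mathbb D$ be a small disc centred at $u_0$. We study the problem when $P$ is close to $P_0$ and $\varepsilon=u_*-u$ is small. Every construction at $u_0$ is repeated symmetrically at $-u_0$.

Near $z_*$, use the coordinate $s$ defined by $x=u_*-s^2$, oriented so that $J$ is $\{s\ge\sqrt\varepsilon\}$. The points $\pm s$ correspond to the roots $\zeta_1,\zeta_2$. The function

$$H(x)=\frac1{4-q}\Big(S-(2-q)\sum_{i\ge3}V(\zeta_i(x))\Big)$$

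is holomorphic in $\mathbb D$. Since $q-2=2\cos2\pi\theta$, condition (b) for $E=V-H$ reads

$$E(s+i0)+E(s-i0)=2\cos(2\pi\theta)\,E(-s).\tag{4.7}$$

The function $E$ may have a simple pole at $0$ and an inverse square root singularity at $\sqrt\varepsilon$.

Put $\theta_1=\theta$, $\theta_2=1-\theta$ and $\kappa=\varepsilon^2/16$, and define

$$\chi=-\frac s2\Big(1+\sqrt{1-\varepsilon/s^2}\Big),\qquad E_i=\frac{\chi^{2\theta_i}-\eta_i\chi^{-2\theta_i}}{\chi^2-\kappa\chi^{-2}}\quad(i=1,2),$$

with principal powers. The relevant values of the $\eta_i$ are

$$\eta_i=(\varepsilon/4)^{2\theta_i}.\tag{4.8}$$

For these values, and with $s=-\sqrt\varepsilon\cosh\psi$,

$$E_i=(\varepsilon/4)^{\theta_i-1}\,\frac{\sinh(2\theta_i\psi)}{\sinh(2\psi)},\qquad|\operatorname{Im}\psi|<\pi.$$

Thus $E_1$ and $E_2$ solve (4.7) and have the permitted singularities. These lie at $\psi=i\pi/2$ and $\psi=i\pi$, so that

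$$\frac{E_2}{E_1}\to\delta\ \text{ as }s\to0,\qquad\frac{E_2}{E_1}\to-\delta\ \text{ as }s\to\sqrt\varepsilon,\qquad\delta:=(\varepsilon/4)^{1-2\theta}.\tag{4.9}$$

For any two solutions $E,\hat E$ of (4.7), the expression

$$s\sqrt{\varepsilon-s^2}\,\big(E(s)\hat E(-s)-E(-s)\hat E(s)\big)$$

is even, locally bounded and has no jump. It is therefore holomorphic in $x$. For the pair $E_1,E_2$ it is entire, with a non-zero limit at infinity, so it is a non-zero constant. By Cramer's rule,

$$V=H(x)+A(x)E_1+B(x)E_2\tag{4.10}$$

for unique functions $A,B$ holomorphic in $\mathbb D$.

Put $x_0=u_*-\varepsilon/2$ and $\xi=-\chi^2$, so that $x-x_0=\xi+\kappa/\xi$. Summing (4.10) over $\pm s$ gives

$$W=W_0+2\cos(\pi\theta)\,\frac{(\eta_1A+\xi B)\,\xi^{-\theta}-(A+\eta_2B/\xi)\,\xi^{\theta}}{\xi-\kappa/\xi},\tag{4.11}$$

with $W_0$ holomorphic in $\mathbb D$.

We now regard $\mathbf p=(P,\varepsilon,\eta_1,\eta_2)$ as a set of independent complex parameters, close to $\mathbf p_0=(P_0,0,0,0)$.

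**Proposition 4.3.** *There are functions $A,B$ on $\mathbb D$, and $\omega$ away from $\pm z_*$, which are holomorphic in $\mathbf p$ near $\mathbf p_0$ and have the following properties.*

1. *They satisfy (a) and (b) away from $\pm z_*$, and (4.10) over an annulus along $\partial\mathbb D$, with the symmetric condition at $-u_0$. These conditions determine them uniquely.*
2. *For admissible pairs, with $\eta_i$ given by (4.8), they are the solution of Proposition 4.2.*

*Proof.* Over the annulus, the $E_i$ are holomorphic in $\mathbf p$ and satisfy (4.7). At $\mathbf p_0$ they equal $(-s)^{2\theta-2}$ and $(-s)^{-2\theta}$. These are independent because $0<\theta<1/2$, and they stay so near $\mathbf p_0$.

Use (4.10), with $S=0$, to extend the bundle of Proposition 4.2 across $\pm\mathbb D$. A section over $\mathbb D$ consists of $A$, $B$ and a holomorphic differential on the other components of $Q^{-1}(\mathbb D)$. This defines a holomorphic family of bundles. It contains the original bundles when (4.8) holds, so $\dim H^0=\dim H^1$ throughout.

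At $\mathbf p_0$, a global section has $\omega=O(|z\mp z_*|^{2\theta-1})$, and so it vanishes by Lemma 4.1. Hence $H^0=H^1=0$ near $\mathbf p_0$. We conclude as in Proposition 4.2, using the local solution $V=S/(4-q)$ near $\pm z_*$. ∎

## 5. Singularities: proof of Theorem 2.2

### 5.1. A differential system

Let $0<t<t_c$, and put $\Delta_2=y'(z_*)$. Write $\omega^\bullet=\sum_jm_jz^{-j-1}$. By Proposition 4.2, each $m_j=\int\zeta^j\sigma^\bullet$ is a series in $(R,P)$ with nonnegative coefficients. Equation (4.1) gives

$$\Delta_2\,\dot P(z_*)=\omega^\bullet(z_*)>0,\qquad\dot u_*=-\dot P(z_*).\tag{5.1}$$

Thus $\Delta_2>0$, and $\dot u>0>\dot u_*$. The inequality $\Delta_2\ge0$ persists at $t_c$, and reads

$$\sum_j(2j+1)\,a_j\,z_*^{-2j-2}\le1.\tag{5.2}$$

Hence $y'$ does not vanish for $|z|>z_*$. All zeros of $Q'$ other than $\pm z_*$ lie in this region, because $[z^3]P>0$.

Since $\deg\dot P<\deg Q'$, equation (4.1) determines $\dot P$:

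$$\dot P\equiv\omega^\bullet/\omega^\circ\pmod{Q'}.\tag{5.3}$$

Let $\Pi$ be the multiple of $zQ'(z)/(z^2-z_*^2)$ that equals $1$ at $z_*$. Then $\dot P+\dot u_*\Pi$ depends only on $\omega^\bullet/\omega^\circ$ near the other zeros of $Q'$. It is thus holomorphic in the parameters, including at $t_c$.

By (3.8), $\Phi$ and $\dot\Phi$ are determined by $\varphi^\circ$ and $\varphi^\bullet$. Equations (3.10) and (5.3) therefore form an autonomous differential system for $(R,P)$. Finally, (3.1) and the identity $\omega^\bullet=y'\dot G(y)$ give

$$\dot Z=\frac qb\sum_kg_k\sum_{j\le k}m_j\,[z^j]\,y(z)^k.\tag{5.4}$$

This is a polynomial with nonnegative coefficients in the $a_j$ and $m_j$. The factor that multiplies $m_2$ is positive.

### 5.2. First case: $u<u_*$ at $t_c$

At least one of $\Delta_1,\Delta_2$ vanishes at $t_c$. Otherwise the differential system would be regular there, and Pringsheim's theorem would contradict the definition of $t_c$.

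We claim that

$$\dot\Delta_i=-N_i/\Delta_i+\tilde N_i\qquad(i=1,2),\tag{5.5}$$

where $N_i,\tilde N_i$ are holomorphic in $(R,P)$ and $N_i>0$ at $t_c$. For $i=1$, this follows from (3.10) and $\dot\Delta_1=-\Phi''(R)\dot R-\dot\Phi'(R)$.

For $i=2$, differentiate $\omega^\bullet=y'\dot P+Q'\dot y$ once and twice in $z$, and evaluate at $z_*$. Since $Q''\dot z_*=\dot P'$, we find

$$Q''\dot y=(\omega^\bullet)'-y''\dot P-\Delta_2\dot P',\qquad2Q''\dot\Delta_2=(\omega^\bullet)''-y'''\dot P-\Delta_2\dot P''-Q'''\dot y.$$

The polynomial $\Delta_2\dot P$ is holomorphic in $(R,P)$. Up to a holomorphic term, we thus have

$$2Q''\dot\Delta_2=\big(y''Q'''/Q''-y'''\big)\,\dot P(z_*).$$

At $z_*$ we have $y''>0$, while $y'''$, $Q''$ and $Q'''$ are negative. With (5.1), this proves (5.5).

If $\Delta_i(t_c)=0$, then (5.5) gives $\Delta_i^2\sim2N_i\,(t_c-t)$ on the real axis. Treat the $\Delta_i$ as additional unknowns, and continue the solution along the arcs $|t_c-t|=r$, $|\arg(t_c-t)|<\pi$.

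As long as $|\Delta_i|$ stays comparable to $\sqrt r$, the pair $(R,P)$ moves by $O(\sqrt r)$. The derivative of $\Delta_i^2$ is then $-2N_i(t_c)+O(\sqrt r)$. Hence, for small $r$, the estimate on $\Delta_i^2$ persists along the whole arc. In a slit neighbourhood of $t_c$ we obtain

$$(R,P)(t)=(R,P)(t_c)-\mathbf v\sqrt{t_c-t}+o\big(\sqrt{|t_c-t|}\big),$$

where $\mathbf v\ne0$ has nonnegative coordinates.

The $a_j$ and $m_j$ increase with $t$, and all first derivatives of $m_2$ in $(R,P)$ are positive. By (5.4),

$$\dot Z(t_c)-\dot Z(t)\sim C\sqrt{t_c-t},\qquad C>0.\tag{5.6}$$

Laplace's method in (3.9) gives $\beta=3/2$ if $\Delta_1(t_c)>0$, and $\beta=5/2$ otherwise.

### 5.3. Second case: $u=u_*$ at $t_c$

We apply Proposition 4.3 with $P_0=P(t_c)$. Let $z_0=z_*(P_0)$. The polynomial $P_0-P(t)$ has nonnegative coefficients, and $(P_0-P)(z_0)\le u_*-u_0\le\varepsilon$. Hence, for real $t<t_c$,

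$$P-P_0=O(\varepsilon).\tag{5.7}$$

The velocities $\dot u_*$ and $\dot u$ are the limits of $-V^\bullet/V^\circ$ at $s=0$ and at $s=\sqrt\varepsilon$. For $u_*$ this is (5.1). For $u$ it holds because $y(\zeta(x))$ has a non-zero term in $\sqrt{x-u}$. By (4.9),

$$\dot u_*=-\frac{(A^\bullet+\delta B^\bullet)(u_*)}{D_+},\qquad\dot u=-\frac{(A^\bullet-\delta B^\bullet)(u)}{D_-},\tag{5.8}$$

where $D_+=(A^\circ+\delta B^\circ)(u_*)$ and $D_-=(A^\circ-\delta B^\circ)(u)$.

**The coefficients at the singular point.** A subscript $0$ on $A$ or $B$ denotes its value at $\mathbf p_0$. There, (4.11) reads

$$W=W_0+2\cos(\pi\theta)\big(B_0(x)\,(x-u_0)^{-\theta}-A_0(x)\,(x-u_0)^{\theta-1}\big).\tag{5.9}$$

We make three observations.

- $A_0^\bullet(u_0)\ne0$. Otherwise $W^\bullet=O((x-u_0)^{-\theta})$, which contradicts (4.6) because $\theta<1/2$.
- $A_0^\circ(u_0)=0$. Otherwise, by (5.8), $\dot u$ and $\dot u_*$ would have the same non-zero limit, whereas their signs are opposite.
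- The numbers $B_0^\circ(u_0)$ and $A_1:=(A_0^\circ)'(u_0)$ are not both zero. Otherwise (5.9) would give $\rho(x)=O((u_0-x)^{2-\theta})$. But $1-\Phi'(r)\ge\Phi'(R)-\Phi'(r)\ge C(R-r)$, so (3.11) gives $\rho(x)\ge C'(u_0-x)^{3/2}$.

We call $\nu$ *critical* if $B_0^\circ(u_0)\ne0$, and *tricritical* otherwise. The leading singular term of $w$ at $u_0$ is then a non-zero multiple of $(x-u_0)^{1-\theta}$ or of $(x-u_0)^{1+\theta}$, respectively. Singularity analysis in the variable $x^{-2}$ (recalled in Section 5.4) gives $\beta=2-\theta$ or $\beta=2+\theta$.

**The dependence on $\eta_1$.** Since $A_0^\circ(u_0)=0$, the solution $\omega^\circ$ found at $\mathbf p_0$ also solves the problem at $(P_0,0,\eta_1,0)$. Its coefficients there are

$$A^\circ=A_0^\circ,\qquad B^\circ=B_0^\circ-\eta_1A_0^\circ/(x-u_0).$$

From now on the $\eta_i$ are given by (4.8), so that $\eta_2=o(\varepsilon)$. Whenever (5.7) holds, for real or complex $\varepsilon$, uniqueness and holomorphy in $\mathbf p$ give

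$$A^\circ=A_0^\circ+O(\varepsilon),\qquad B^\circ=B_0^\circ-\frac{\eta_1A_0^\circ}{x-u_0}+O(\varepsilon),\qquad a_j=a_j(t_c)+O(\varepsilon).\tag{5.10}$$

In contrast, $W^\bullet$ does depend on $\eta_1$. By (4.11), its $\eta_1$-derivative at $\mathbf p_0$ has a non-zero term in $(x-u_0)^{-1-\theta}$. Hence some moment $\int x^{2\ell}\sigma^\bullet$, with $\ell\ge1$, has a non-zero $\eta_1$-derivative.

At fixed $P=P_0$, all moments increase with $u$, and $\varepsilon=o(\eta_1)$. This derivative is therefore negative. Each $m_j$ is a nonnegative combination of moments, and $m_2$ involves every moment of positive even order. Thus $\partial_{\eta_1}m_j\le0$ and $\partial_{\eta_1}m_2<0$ at $\mathbf p_0$. By (5.4) and (5.10), whenever (5.7) holds,

$$\dot Z(t_c)-\dot Z\sim C\varepsilon^{2\theta},\qquad C>0.\tag{5.11}$$

It remains to express $\varepsilon$ in terms of $t$.

**Lemma 5.1.** *As functions of $\varepsilon$, both $P$ and $t$ continue analytically to a small sector $|\arg\varepsilon|\le\pi/2$. In this sector (5.7) holds, and $dt/d\varepsilon\sim-C\varepsilon^\mu$ with $C>0$. Here $\mu=1-2\theta$ in the critical case and $\mu=1$ in the tricritical case.*

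*Proof.* Take $\varepsilon$ as the independent variable in (5.3) and (5.8), using $\dot\varepsilon=\dot u_*-\dot u$. We continue the real solution along the arcs $|\varepsilon|=r$. Both numerators in (5.8) tend to $A_0^\bullet(u_0)\neq0$. It therefore suffices to show that the continuation exists, satisfies (5.7), and has $D_\pm\sim\pm C_0\varepsilon^\mu$ for some $C_0\ne0$. The sign of $C$ is read on the real axis.

*Critical case.* As long as $|P-P_0|\le L|\varepsilon|$, equation (5.10) gives $D_\pm\sim\pm B_0^\circ(u_0)\,\delta$. For small $r$, the derivative $dP/d\varepsilon$ is then bounded by a constant independent of $L$. If $L$ is large enough, the condition $|P-P_0|\le L|\varepsilon|$ thus persists along the whole arc.

*Tricritical case.* Put $a=A^\circ(x_0)$. Since $\delta\eta_1=\varepsilon/4$, equations (5.7) and (5.10) give

$$D_\pm=a\pm A_1\varepsilon/4+o(\varepsilon),\qquad a=O(\varepsilon).\tag{5.12}$$

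We must show that $a=o(\varepsilon)$.

On the annulus, (4.11) writes $W$ uniquely as a combination of $1$, $(x-u_0)^{\theta}$ and $(x-u_0)^{-\theta}$ with single-valued coefficients. For $W^\circ$, the last coefficient is $2\cos\pi\theta$ times

$$\Big(\frac{\eta_1A^\circ}\xi+B^\circ\Big)\Big(\frac\xi{x-u_0}\Big)^{-\theta}\frac1{1-\kappa/\xi^2}.$$

Let $\mathcal R$ be the integral of this function around the annulus, divided by $2\pi i$.

We have $\xi=x-x_0+O(\varepsilon^2)$ and $x_0-u_0=O(\varepsilon)$. The first factor is therefore $\eta_1a/(x-x_0)+\tilde B(x)+O(\varepsilon^2)$, with $\tilde B$ holomorphic in $\mathbb D$. By (5.10), $\tilde B(u_0)=O(\varepsilon)$. The product of the other two factors is $1+\theta(x_0-u_0)/(x-u_0)+O(\varepsilon^2)$. Hence

$$\mathcal R=\eta_1a+O(\varepsilon^2).\tag{5.13}$$

Along the solution, $\partial_tW^\circ=\partial_xW^\bullet$. This identity holds separately for each of the three components, and it survives analytic continuation. Thus $\dot{\mathcal R}=O(1)$. Moreover $\mathcal R=0$ at $t_c$.

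On the real axis, (5.12) and the signs of $\dot u,\dot u_*$ give $|\dot\varepsilon|\ge C/\varepsilon$. Hence $t_c-t$ and $\mathcal R$ are $O(\varepsilon^2)$. By (5.13), $a=O(\varepsilon^{2-2\theta})=o(\varepsilon)$.

Now follow an arc for as long as $|P-P_0|\le L|\varepsilon|$ and $|a|\le|A_1\varepsilon|/8$. By (5.12), $dP/d\varepsilon=O(1)$ and $dt/d\varepsilon=O(\varepsilon)$, with constants independent of $L$. Then $\mathcal R=O(\varepsilon^2)$, and again $a=o(\varepsilon)$. For $L$ large and $r$ small, both conditions persist along the whole arc. ∎

By the lemma, $(t_c-t)^{1/(1+\mu)}$ is a function of $\varepsilon$ whose derivative has a positive limit in the sector. It can thus be inverted. This gives $\varepsilon\sim C(t_c-t)^{1/(1+\mu)}$ in a sector $|\arg(t_c-t)|\le\phi$, with $\phi>\pi/2$. By (5.11), in this sector,

$$\dot Z(t_c)-\dot Z(t)\sim C(t_c-t)^{\theta/(1-\theta)}\quad\text{or}\quad C(t_c-t)^{\theta},\tag{5.14}$$

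in the critical and tricritical cases respectively.

### 5.4. Conclusion

Let $|t_1|=t_c$ with $(t_1/t_c)^p\ne1$. The series $R$ and $a_0$ contain the monomial $t$, and also $t^{k/2}$ whenever $g_k>0$. Hence $|R(t_1)|<R(t_c)$ and $|a_0(t_1)|<a_0(t_c)$. This has three consequences.

- The pair $(R,P)(t_1)$ is dominated by an admissible pair.
- We have $|\Phi'(R)|<1$ at $t_1$, so that $\Delta_1\ne0$.
- The zeros of $Q'$ satisfy $|z|\ge z_*(t_c)$, and $y'$ does not vanish in this region, by (5.2).

The system (3.10), (5.3) is therefore regular at $(R,P)(t_1)$, and $\dot Z$ is analytic at $t_1$. Since $Z/t^2$ is a series in $t^p$, the remaining $p$ points of the circle behave like $t_c$.

We can now apply the transfer theorem [27, Ch. VI]. Suppose that a series is analytic in a disc of radius larger than $1$, apart from an acute sector $|\arg(t-1)|\le\phi_0$. If it equals $C_0-(C+o(1))(1-t)^\gamma$ near $1$, with $0<\gamma<1$, then its coefficients are asymptotic to $Cn^{-1-\gamma}/|\Gamma(-\gamma)|$.

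Apply this to $\dot Z/t$, in the variable $(t/t_c)^p$. Equations (5.6) and (5.14) give the announced values of $\alpha$. In particular, $t_c$ is the radius of convergence of $Z$. This proves Theorem 2.2. ∎

## 6. The existence of a critical point: proof of Theorem 2.3

Define two sets of values of $\nu$ by conditions at $t=t_c$:

$$\mathcal H=\{u<u_*,\ \Delta_2>0\},\qquad\mathcal L=\{u<u_*,\ \Delta_1>0\}.$$

They are disjoint, by Section 5.2. Since $(1,\infty)$ is connected, Theorem 2.3 follows from the next two lemmas.

**Lemma 6.1.** *Both sets are open. The set $\mathcal H$ contains all $\nu$ close to $1$, and $\mathcal L$ contains all large $\nu$.*

*Proof.* Let $\nu_0\in\mathcal H$. Choose $t_0$ just below $t_c(\nu_0)$, so that $\Delta_1(t_0)$ is small. Solutions of a differential system depend continuously on parameters. For $\nu$ near $\nu_0$, the solution is therefore regular up to $t_0$, and close there to its value for $\nu_0$.

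By (5.5), $\Delta_1^2$ then decreases at a rate bounded away from $0$. Hence $(R,P)$ moves by only $O(\Delta_1(t_0))$ between $t_0$ and $t_c(\nu)$, and $\nu\in\mathcal H$. The same argument with $\Delta_2$ shows that $\mathcal L$ is open.

*Small $b$.* Since $R\ge\Phi(R)\ge qg_dR^{d/2}$, both $t$ and $u$ are bounded by a constant $C$ independent of $b$. As long as $P'(3C)\le1/2$, we have $\zeta(u)\le2C$ and $\zeta'(u)\le2$. Then $a_j\le2bC(2C)^{2j}$ and $P=O(b)$. For small $b$, the condition on $P'$ therefore persists up to $t_c$. There $u_*\ge3C/2>u$ and $\Delta_2\ge y'(3C)=1-O(b)>0$.

*Large $b$.* By (5.2), $y(z_*)\le2z_*$ and $bt\le a_0\le z_*^2$. Hence

$$P'(0)\le bU(2z_*)/z_*\le2^d\,bU'(z_*)\le2^d\big(P'(z_*)-P'(0)\big)=2^dQ'(0).$$

So $Q'(0)\ge1/(1+2^d)$, and concavity gives $z_*\le Cu_*$ with $C=2(1+2^d)$.

As long as $u\le u_*/2$, we have $f'(u)\le2f(u_*)/u_*\le2y(z_*)/u_*\le4C$. By (3.8), $\Phi'(R)\le qf'(u)/b$, which is at most $1/2$ for large $b$. Then $R\le2t\le2C^2u_*^2/b$. For large $b$, the condition $u\le u_*/2$ therefore persists up to $t_c$, and $\Delta_1\ge1/2$. ∎

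**Lemma 6.2.** *If $q\le2$ or $d=4$, every $\nu$ outside $\mathcal H\cup\mathcal L$ is critical.*

*Proof.* We work at $t_c$. Two cases must be excluded: $u<u_*$ with $\Delta_1=\Delta_2=0$, and the tricritical case. In both, $V^\circ=y'/Q'$ has a finite limit at $\zeta(u)$. This follows from $\Delta_1=0$ in the first case, and from (4.10) in the second. Put $V_i=V^\circ(\zeta_i(u))$, where $\zeta_2(u)$ is the real root in $[z_*,\infty)$. Letting $x\to u$ in (b) gives

$$c=2V_1+(2-q)\sum_{i\ge2}V_i=qV_1+(2-q)\,w'(u).\tag{6.1}$$

We claim that $V_1\le V_2\le0$. In the first case, $y'$ is increasing and concave, $-Q'$ is increasing and convex, and both vanish at $z_*$. Their ratio $-V^\circ$ is thus positive and decreasing on $(\zeta(u),\infty)$. In the second case, $V_1=V_2$ is the limit of $y'/Q'$ as $z\downarrow z_*$, and this ratio is negative for $z>z_*$.

If $q\le2$, the right-hand side of (6.1) is nonpositive, because $w'(u)<0$. This contradicts $c>0$.

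If $q>2$ and $d=4$, the claim and (6.1) give $c\le(q-2)|V_3|$. The third root satisfies $\zeta_3(u)\le-\sqrt3\,z_*$. At this point $|Q'|\ge2Q'(0)$ and $0\le y'\le1$. Hence $c\,Q'(0)<1$, which contradicts (4.4). ∎

## 7. The Potts model on tetravalent maps: proof of Theorem 2.1

Let $d=4$. By Theorems 2.2 and 2.3, it suffices to show that any critical $\nu$ equals $\nu_c$. We work at $t=t_c$.

### 7.1. A hypergeometric equation

Divide $z$, $y$ and $w$ by $z_*$, and divide $x$ by $u_*=\frac23Q'(0)z_*$. In these units,

$$x=(3z-z^3)/2,\qquad y=z+\hat a/z+\cdots,\qquad\hat a=a_0/z_*^2.$$

Equation (3.12) holds with $c$ replaced by $\hat c=\frac23c\,Q'(0)$. We have $P'(0)=3bg_4a_0$ by (3.4), and $Q'(0)=3bg_4z_*^2$ by definition of $z_*$. Therefore

$$1/Q'(0)=1+\hat a,\qquad c=\tfrac32(1+\hat a)\,\hat c.\tag{7.1}$$

Let $\partial=d/dx$, and consider the operator

$$\mathcal D=(x^2-1)^2\partial^3+2x(x^2-1)\partial^2+\Big(\frac{1-x^2}9-4\theta^2\Big)\partial+\frac x9.$$

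With $T=1/(1-x^2)$, a direct computation gives, for any exponent $e$,

$$\mathcal D\,T^e=8x\Big(e\big((e+1)^2-\theta^2\big)\,T^{e+1}-\big(e+\tfrac12\big)\big(e^2-\tfrac1{36}\big)\,T^e\Big).\tag{7.2}$$

We claim that $\mathcal Dy$, seen as a function of $z$, is constant. We check that $V=\partial\,\mathcal Dy$ satisfies the hypotheses of Lemma 4.1.

- It is holomorphic outside $[-1,1]$, because $Q'$ has no zero there.
- It satisfies (b) with $S=0$, by (3.12) and because $\mathcal Dx$ is constant.
- At infinity, $y$ is a series in $x^{1/3},x^{-1/3},x^{-1},\dots$. By (7.2), $\mathcal Dy$ is bounded, so that $m=\lambda=0$.
- Near $z=\pm1$, we have (4.10) with $A_0^\circ(u_0)=0$. Thus $y$ is a sum of power series in $1-x^2$, multiplied by its powers $0$, $1-\theta$ and $1+\theta$. By (7.2), the same holds for $\mathcal Dy$.

Lemma 4.1 proves the claim. Write $y_i=y(\zeta_i(x))$ and recall that $w=y_1+y_2+y_3$. The differences $y_i-y_j$ are annihilated by $\mathcal D$. Applying $\mathcal D$ to (3.12) shows that $(6-2q)w-3\hat cx$ is annihilated as well.

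### 7.2. The critical temperature

Put $x=iv$ with $v>0$. For $r\in\{1,\frac13,-\frac13\}$ and $e=-r/2$, equation (7.2) gives a solution $\Psi_r(v)\sim v^r$ at infinity:

$$\Psi_r=\sum_{j\ge0}\frac{(e)_j\,(e+1-\theta)_j\,(e+1+\theta)_j}{(e+\frac32)_j\,(e+\frac56)_j\,(e+\frac76)_j}\;T^{e+j}.$$

The coefficients are asymptotic to $C_rj^{-3/2}$, where

$$C_r=\frac{e\,\Gamma(e+\frac32)\,\Gamma(e+\frac56)\,\Gamma(e+\frac76)}{\Lambda(e+1)}.$$

Since $1-T\sim v^2$ as $v\to0$, we have $\Psi_r'(0)=-2\sqrt\pi\,C_r$. The triplication formula gives

$$\Psi_1'(0)=\sqrt{q/3},\qquad\Psi_{1/3}'(0)=\frac{2\pi^{3/2}}{3^{5/2}\Lambda(5/6)},\qquad\Psi_{-1/3}'(0)=-\frac{4\pi^{3/2}}{3^{7/2}\Lambda(7/6)}.$$

As $v\to\infty$,

$$y_1/i=(2v)^{1/3}-(1+\hat a)(2v)^{-1/3}+O(1/v).$$

The other two branches are obtained by changing the cube root. With $\jmath=\exp(2\pi i/3)$, we thus have

$$y_k=\frac w3+i\Big(\jmath^{\,k-1}\,2^{1/3}\,\Psi_{1/3}-\jmath^{\,1-k}\,2^{-1/3}(1+\hat a)\,\Psi_{-1/3}\Big)\qquad(k=1,2,3).$$

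We differentiate in $x$ at $x=0$. There $\zeta_2=-\zeta_3$, and $y'/Q'$ is even. Hence $y_2'(0)=y_3'(0)$, that is,

$$N:=2^{1/3}\,\Psi_{1/3}'(0)=-2^{-1/3}(1+\hat a)\,\Psi_{-1/3}'(0).\tag{7.3}$$

It follows that $y_1'(0)=2N+w'(0)/3$.

Since $\rho$ is even, $y_1'$ and $w'$ have no jump at $0$. The derivative of (3.12) at $0$ therefore reads

$$\hat c=q\,y_1'(0)+(2-q)\,w'(0)=2qN+\tfrac13(6-2q)\,w'(0).$$

The expansion at infinity shows that $(6-2q)w-3\hat cx=-3i\hat c\,\Psi_1$. Hence the last term above equals $\hat c\,(1-\Psi_1'(0))$, and $\hat c=2qN/\Psi_1'(0)$. Together with (7.3), this gives

$$1+\hat a=3\cdot2^{-1/3}\,\frac{\Lambda(7/6)}{\Lambda(5/6)},\qquad\hat c=\frac{2^{7/3}\pi^{3/2}\sqrt q}{9\,\Lambda(5/6)}.$$

By (7.1),

$$q+\nu-1=c=2\pi^{3/2}\sqrt q\ \frac{\Lambda(7/6)}{\Lambda(5/6)^2},$$

so that $\nu=\nu_c$. ∎
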